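\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Definition,style=definition,sibling=theorem]{definition}
\declaretheorem[name=Conjecture,style=definition,sibling=theorem]{conjecture}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbf H}

\title[$k$-AP covering sets and arithmetic Kakeya]
{The Exponent of $k$-AP Covering Sets and a New Bound
for the Arithmetic Kakeya Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

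\begin{document}
\begin{abstract}
A set $A\subseteq\NN_0$ is $k$-AP covering when every large integer is the
last term of a $k$-term progression whose other terms lie in $A$.
Kiss, S\'andor, and Yang conjectured that the counting function of such a set
cannot grow more slowly than $n^{(k-2)/(k-1)}$, and Saengrungkongka refuted
this for $k\geq 6$. We refute it for every $k\geq4$, with an explicit power
saving. We also identify the optimal exponent as the reciprocal of a
sum-difference constant, and place it between $0.521$ and $0.537$ for $k=4$.
Finally, we lower the Katz--Tao exponent in the Arithmetic Kakeya Conjecture
from $1.67513\ldots$ to $1.673$, which gives a new lower bound on covering
sets for large $k$.
\end{abstract}
\maketitle

\section{Introduction}

\begin{definition}
Let $k\geq3$. We call $A\subseteq\NN_0$ \emph{$k$-AP covering} if every
integer $x$ above some threshold $n_0\in\NN_0$ admits a $d\in\NN_0$ with
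$\{x-d,x-2d,\dots,x-(k-1)d\}\subseteq A$.
We write $A(n)=|A\cap\{0,1,\dots,n\}|$.
\end{definition}

These sets were introduced by Kiss, S\'andor, and Yang \cite{KSY}. Their
motivating example is the \emph{generalized Stanley sequence} $S_k(A_0)$,
obtained by greedily extending a finite set $A_0$ while avoiding nonconstant
$k$-term progressions. Counting pairs of elements, as in \cite{GeR,Moy}, shows
that $A(n)=\Omega(n^{1/2})$ for every $k$-AP covering set, and this order is
attained for $k=3$. For general $k$, a random set achieves
$A(n)=n^{\frac{k-2}{k-1}+o(1)}$ \cite[Thm.~3]{KSY}, which led to the following
prediction.

\begin{conjecture}[{\cite[Conj.~1(ii)]{KSY}}]\label{conj:ksy}
Every $k$-AP covering set satisfies $A(n)=\Omega\big(n^{\frac{k-2}{k-1}}\big)$.
\end{conjecture}

Saengrungkongka \cite{Sae} disproved this for $k\geq6$, saving an unspecified
power $n^{\eps_k}$, and left $k=4$ and $k=5$ open. Our first result, proved in
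Section~\ref{sec:hexagon}, settles both cases and makes the saving explicit.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every $k\geq4$, there is a $k$-AP covering set $A$ with
$$A(n)\leq n^{\frac{k-2}{k-1}-\frac{4}{11(k-1)}+o(1)}.$$
Hence Conjecture~\ref{conj:ksy} holds only for $k=3$.
\end{restatable}

The proof rests on a formula for the optimal exponent. For a finite set
$R\subset\QQ$ of at least two \emph{slopes}, let $\sigma(R)\in[1,2]$ be the
least constant such that the Shannon entropy inequality
\begin{equation}\label{eq:sd}
H(T)\leq\sigma(R)\max_{t\in R}H(Y+tT)
\end{equation}
holds for all finitely supported rational random variables $Y,T$, independent
or not. These are the sum-difference constants of Katz and Tao
\cite{KT99,KT02}, in Ruzsa's entropy form (see \cite{GR,Tao}). Put
$$R_k=\Big\{1,\frac12,\dots,\frac1{k-1}\Big\},\qquad
\alpha_k=\frac1{\sigma(R_k)}.$$

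\begin{restatable}{theorem}{exactthm}\label{thm:exact}
Let $k\geq3$. Every $k$-AP covering set with threshold $n_0$ satisfies
$A(n)\geq(n-n_0)^{\alpha_k}$ for all $n>n_0$. Conversely, some $k$-AP covering
set satisfies $A(n)\leq n^{\alpha_k+o(1)}$, and covers every large $x$ with
$d\geq1$.
\end{restatable}

The restriction $d\geq1$ is part of the original definition in \cite{KSY}, so
our results apply under either convention. In the two new cases the
conjectured exponents were $2/3$ and $3/4$, and the true ones are well below
these.

\begin{restatable}{theorem}{smallthm}\label{thm:small}
We have $\frac{12}{23}\leq\alpha_4<0.537$ and $\frac47\leq\alpha_5<0.645$.
\end{restatable}

For large $k$, it is shown in \cite{Sae}, following Green and Ruzsa
\cite[Thm.~1.2]{GR}, that some $c>0$ gives
$\alpha_k\leq1-c/\log\log k$. We do not improve this order of magnitude, but
Theorem~\ref{thm:exact} lets us take $c=\log2-o(1)$ in the same construction.

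\begin{restatable}{theorem}{largethm}\label{thm:large}
For all large $k$,
$$\alpha_k\leq1-\frac{\log2}{\log\log k+2\log\log\log k+O(1)}.$$
\end{restatable}

\subsection{Relation to Arithmetic Kakeya Conjecture}

Let $\beta=\inf_R\sigma(R)$, the infimum over all finite sets of slopes.

\begin{conjecture}[Arithmetic Kakeya Conjecture]\label{conj:ak}
$\beta=1$.
\end{conjecture}

Several equivalent statements are given in \cite[Thm.~1.1]{GR}. In 2002, Katz
and Tao \cite{KT02} proved that $\beta\leq1.67513\ldots$, the largest root of
$z^3-4z+2$. This is listed as the record in \cite{GR,Tao}, and we know of no
later improvement. (The recent bounds of Tomar and of Farnamfar, see
\cite{Far}, concern three slopes and exceed $1.82$.) We improve it in
Section~\ref{sec:kakeya}.

\begin{restatable}{theorem}{kakeyathm}\label{thm:kakeya}
We have $\beta<1.673$.
\end{restatable}

In the original language of Katz and Tao, write
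$\pi_r(B)=\{x+ry:(x,y)\in B\}$ and $\pi_\infty(B)=\{y:(x,y)\in B\}$. The theorem
provides $r_1,\dots,r_\ell\in(\QQ\cup\{\infty\})\setminus\{-1\}$ such that
$$|\pi_{-1}(B)|\leq\max_i|\pi_{r_i}(B)|^{1.673}$$
for every finite $B\subset\ZZ^2$. To see this, pick one point $(x,y)\in B$ for
each value of $x-y$, and apply \eqref{eq:sd} to a uniformly random such point
with $T=x-y$, $Y=y$, and $t=1/(1+r)$.

The constant $\sigma(R)$ is unchanged by affine bijections of the slopes,
because $Y+(at+b)T=(Y+bT)+t(aT)$. Any finite $R$ can be translated into the
positive rationals and then divided by the product of its numerators, after
which it lies in $R_k$ for all large $k$. Hence $\alpha_k$ increases to
$1/\beta$, and the results above give the following.

\begin{corollary}
Conjecture~\ref{conj:ak} holds if and only if $\alpha_k\to1$. Unconditionally,
$\alpha_k>0.5977$ for all large $k$. The $n$-th term of $S_k(A_0)$ is
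$O(n^{23/12})$ for $k\geq4$, is $O(n^{7/4})$ for $k\geq5$, and is
$O(n^{1.673})$ for all large $k$.
\end{corollary}

The ``only if'' direction of the equivalence was proved in \cite{Sae}, where
the other direction was anticipated.

\subsection{Notation}

We write $\NN_0$ for the nonnegative integers and $\{z\}$ for the fractional
part of $z$. Logarithms are natural unless we speak of bits. All random
variables take finitely many values. For a pair $g=(Y,T)$ we put
$L_t=L_t(g)=Y+tT$. Any two of the variables $L_t$ determine $g$. We call $g$
\emph{injective} if $T$ alone determines $g$. The substitution
\begin{equation}\label{eq:coords}
(Y,T)=(-D,X),\qquad X-jD=jL_{1/j}
\end{equation}
translates between slopes in $R_k$ and progressions.

\section{Transference: Proof of
\texorpdfstring{Theorem~\ref{thm:exact}}{the exponent formula}}
\label{sec:transfer}

The construction has two steps. We first turn a pair of random variables into
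a finite planar set with small projections. We then project that set at random
to cover an interval of integers. The first step is Ruzsa's passage from
entropy to cardinality (see \cite[\S2]{GR}), and the second adapts
\cite[Prop.~2.1]{GR}. We begin with a remark that will be used throughout.

\begin{lemma}\label{lem:cond}
Inequality \eqref{eq:sd} holds for $\QQ^M$-valued $Y,T$. It also holds with all
entropies conditioned on an arbitrary random variable $W$.
\end{lemma}
\begin{proof}
For the first claim, apply a linear map $\QQ^M\to\QQ$ that is injective on the
supports of $T$ and of each $L_t$ with $t\in R$. For the second, we may assume
by continuity that each $M\cdot\mathbb P(W=w)$ is an integer. Take $M$
independent pairs, of which $M\cdot\mathbb P(W=w)$ have the law of $(Y,T)$ given
$W=w$, and apply the first claim.
\end{proof}

\begin{lemma}\label{lem:typical}
Let $0<\gamma<\sigma(R)$. For all large $N$, there is a set $E\subset\ZZ^2$ of
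$N$ points $(y,\tau)$ with distinct second coordinates such that, for each
$t\in R$, the form $y+t\tau$ takes at most $N^{1/\gamma}$ values on $E$.
\end{lemma}
\begin{proof}
Choose $(Y,T)$ with $H(T)>\gamma h$, where $h=\max_{t\in R}H(L_t)$, and then
$\eps>0$ with $H(T)-\eps>\gamma(h+\eps)$. Draw $M$ independent copies of
$(Y,T)$. Call the outcome typical if, for each $Z\in\{T\}\cup\{L_t:t\in R\}$,
the observed sequence of values of $Z$ has probability between
$e^{-M(H(Z)+\eps)}$ and $e^{-M(H(Z)-\eps)}$.

By the law of large numbers, the outcome is typical with probability at least
$\frac12$ once $M$ is large. So on the typical outcomes, $T$ takes at least
$\frac12e^{M(H(T)-\eps)}$ values and each $L_t$ takes at most $e^{M(h+\eps)}$.
Take the least $M$ for which the former bound is at least $N$. The latter is
then at most $N^{1/\gamma}$ for large $N$. Keep $N$ typical outcomes with
distinct values of $T$, apply a linear map $\QQ^M\to\QQ$ that separates these
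values, and clear denominators.
\end{proof}

Taking the uniform distribution on $E$ shows that $\sigma(R)$ is unchanged if
\eqref{eq:sd} is required only for injective pairs.

\begin{lemma}\label{lem:cover}
Let $E\subset\ZZ^2$ consist of $N$ points $(x,d)$ with distinct first
coordinates. Suppose that $x-jd$ takes at most $S$ values on $E$ for each
$1\leq j\leq k-1$. Then there is a set of integers $B\subset[N,2kN)$ with
$$|B|\leq k^4S(\log_2N+1)$$
such that each integer $z\in[kN,2kN)$ admits an integer $e\geq1$ with
$z-e,\dots,z-(k-1)e\in B$.
\end{lemma}
\begin{proof}
Choose $\theta,\eta\in[0,1)$ uniformly and independently. For $(x,d)\in E$, put
$$x'=kN+\lfloor N\{\theta x+\eta\}\rfloor,\qquad
d'=1+\lfloor N\{\theta d\}\rfloor .$$
Let $B'$ be the set of all numbers $x'-jd'$ with $1\leq j\leq k-1$. Then
$B'\subset[N,(k+1)N)$.

We have $\{\theta x+\eta\}-j\{\theta d\}=\{\theta(x-jd)+\eta\}-i$ for some
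$i\in\{0,\dots,j\}$. Therefore
$$x'-jd'=kN-j+N\{\theta(x-jd)+\eta\}-Ni+\xi,\qquad -1<\xi<j.$$
So each value of $x-jd$ gives at most $(j+1)^2$ values of $x'-jd'$, and
$|B'|\leq k^3S$.

The $N$ variables $x'$ are pairwise independent and uniform on the integers of
$[kN,(k+1)N)$. The number of them equal to a given $z$ in this interval has
mean $1$ and second moment below $2$, so it is positive with probability at
least $\frac12$. Repeat the experiment $\lfloor\log_2N\rfloor+1$ times
independently. With positive probability, every such $z$ occurs as some $x'$,
and is then covered with $e=d'$. Let $B$ be the union of the resulting sets
$B'$ and their translates by $N,2N,\dots,(k-1)N$.
\end{proof}

\exactthm*
\begin{proof}
Given $A$, let $X$ be uniform on $\{n_0+1,\dots,n\}$ and let $D$ be a common
difference that covers $X$. Each $X-jD$ lies in $A\cap\{0,\dots,n\}$. So
\eqref{eq:sd} and \eqref{eq:coords} give
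$\log(n-n_0)\leq\sigma(R_k)\log A(n)$.

For the converse, let $S(N)$ be the least $S$ for which a set $E$ as in
Lemma~\ref{lem:cover} exists. By Lemma~\ref{lem:typical} and
\eqref{eq:coords}, $S(N)\leq N^{\alpha_k+o(1)}$. Let $B_i$ be the set given by
Lemma~\ref{lem:cover} for $N=2^i$, and put $A=\bigcup_{i\geq0}B_i$. This set
covers every $x\geq k$ with $d\geq1$. Since $\min B_i\geq2^i$,
\[A(n)\leq\sum_{2^i\leq n}k^4S(2^i)(i+1)\leq n^{\alpha_k+o(1)}.\qedhere\]
\end{proof}

\section{Hexagonal Construction: Proof of
\texorpdfstring{Theorem~\ref{thm:main}}{the main theorem}}
\label{sec:hexagon}

By Theorem~\ref{thm:exact}, it now suffices to exhibit random variables. We
treat three slopes at a time and then take a product. Small planar examples of
this kind go back to Ruzsa (see \cite{KT99}), and non-uniform weights were used
by Lemm \cite{Lemm}. Computer-generated examples for three slopes appear in
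\cite{GGTW,Tao}.

Given distinct slopes $t_1,t_2,t_3$, use the coordinates
$U=(t_2-t_3)L_{t_1}$ and $V=(t_3-t_1)L_{t_2}$. Then, up to nonzero scalars,
\begin{equation}\label{eq:uv}
L_{t_1},\ L_{t_2},\ L_{t_3},\ T\quad\text{become}\quad
U,\ V,\ U+V,\ U+\tau V,\qquad \tau=\frac{t_2-t_3}{t_1-t_3}.
\end{equation}

\begin{lemma}\label{lem:hexagon}
Suppose that the distinct slopes $t_1,t_2,t_3$ do not form an arithmetic
progression in any order. Then there is an injective pair for which $T$ has
entropy $\frac{11}4$ bits and each $L_{t_i}$ has entropy $\frac32$ bits.
\end{lemma}
\begin{proof}
Let $(U,V)$ equal $(0,0)$ with probability $\frac14$, and each of
$\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$ with probability $\frac18$. The joint
entropy is $\frac{11}4$ bits, and each of $U,V,U+V$ has distribution
$(\frac14,\frac12,\frac14)$. The hypothesis says that
$\tau\notin\{0,1,-1,2,\frac12\}$. So the seven values
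$0,\pm1,\pm\tau,\pm(1-\tau)$ of $U+\tau V$ are distinct.
\end{proof}

\mainthm*
\begin{proof}
Arrange the elements of $R_k$ around a circle in decreasing order, and consider
the $k-1$ triples of consecutive elements. (For $k=4$, the same triple is
counted three times.) None is a progression. Indeed, $1/j$ is strictly convex
in $j$, and a triple that wraps around consists of $1$ and two numbers in
$(0,\frac12]$.

Take independent pairs from Lemma~\ref{lem:hexagon}, one per triple, as the
coordinates of a $\QQ^{k-1}$-valued pair. Each slope lies in exactly three
triples. So, in bits,
$$H(T)=\tfrac{11}4(k-1),\qquad
H(L_t)\leq3\cdot\tfrac32+\tfrac{11}4(k-4)\quad(t\in R_k).$$
Lemma~\ref{lem:cond} gives
$\alpha_k\leq1-\frac{15}{11(k-1)}=\frac{k-2}{k-1}-\frac4{11(k-1)}$, and
Theorem~\ref{thm:exact} supplies the set.
\end{proof}

\section{Four and Five Terms: Proof of
\texorpdfstring{Theorem~\ref{thm:small}}{the bounds for small k}}

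The upper bounds come from larger hexagons. The lower bounds use the method of
Katz and Tao \cite{KT99}; for $k=5$ we simply fit their proof of the exponent
$7/4$ to our slopes. The qualitative bound $\alpha_4>\frac12$ also follows from
\cite{Tao}.

\smallthm*
\begin{proof}
\emph{Upper bound for $k=4$.}
Take $(t_1,t_2,t_3)=(1,\frac13,\frac12)$ in \eqref{eq:uv}, so that $T$ is
proportional to $3U-V$. Give a point of $\ZZ^2$ the weight $40$, $18$, $3$, or
$1$ according as $U^2+UV+V^2$ equals $0$, $1$, $3$, or $4$. The total weight is
$172$. Each of $U,V,U+V$ has weights $5,42,78,42,5$, and so has entropy below
$1.2529$. The variable $3U-V$ has weight $40$ at $0$ and weights
$18,4,18,18,3,1,3,1$ at $\pm1,\dots,\pm8$, so its entropy exceeds $2.3335$. The
ratio is less than $0.537$.

\emph{Upper bound for $k=5$.}
Take $(t_1,t_2,t_3)=(1,\frac14,\frac13)$. Then $T$ is proportional to $8U-V$,
and $L_{1/2}=-(4U+V)$. Let $(U,V)$ be uniform on the $61$ integer points with
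$|U|,|V|,|U+V|\leq4$. Two points with the same value of $8U-V$ have values of
$U+V$ that are congruent modulo $9$, so they coincide. Also $|4U+V|\leq16$.
Hence $H(L_t)/H(T)$ is at most $\log33/\log61<0.8506$ for $t=\frac12$, and at
most $\log9/\log61<0.5345$ for the other three slopes.

As a second example, take the product of the pairs from
Lemma~\ref{lem:hexagon} for the three triples in $R_5$ that contain $\frac12$.
Its corresponding ratios are at most $\frac6{11}$ and $\frac{23}{33}$. Form a
product of copies of the two examples in which the first supplies a share of
$H(T)$ arbitrarily close to $0.324$. This suffices, since both
$0.324\cdot0.8506+0.676\cdot\frac6{11}$ and
$0.324\cdot0.5345+0.676\cdot\frac{23}{33}$ are less than $0.6444$.

\emph{Lower bound for $k=4$.}
We may assume that $X$ determines $D$. Let $h=\max_{1\leq j<k}H(X-jD)$, and put
$a=X-3D$ and $b=X-D$. Then $a,b,a+b$ have entropy at most $h$, and $a-3b=-2X$
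determines $(a,b)$. Let $b'$ be a conditionally independent copy of $b$ given
$a$, and set
$$\Lambda=3h-H(a,b,b')\leq4h-2H(X).$$
Suppose a linear form $z$ in $a,b,b'$ lies in the span of $p,q$ and also in the
span of $p',q'$, and that these four forms span all linear forms. Then
submodularity gives
\begin{equation}\label{eq:sub}
H(z)\leq H(p)+H(q)+H(p')+H(q')-3h+\Lambda.
\end{equation}
We apply this five times.
$$\begin{array}{c|c|c|c}
z&p,\ q&p',\ q'&\text{bound on }H(z)\\\hline
b-b'&b,\ b'&a+b,\ a+b'&h+\Lambda\\
a+b+b'&a+b,\ b'&a+b',\ b&h+\Lambda\\
a-b+b'&a,\ b-b'&a+b',\ b&h+2\Lambda\\
b+b'&a,\ a+b+b'&b,\ b'&h+2\Lambda\\
a+b+2b'&b+b',\ a+b'&a+b,\ b'&h+3\Lambda
\end{array}$$
Since $a-3b=2(a-b+b')-(a+b+2b')$, the third and fifth forms determine $a$ and
$b$, and hence $b'$. Thus $3h-\Lambda\leq2h+5\Lambda$. This gives
$h\leq6\Lambda$, and so $H(X)\leq\frac{23}{12}h$.

\emph{Lower bound for $k=5$.}
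Put $m=X-2D$, let $D'$ be a conditionally independent copy of $D$ given $m$,
and set $\Lambda=3h-H(m,D,D')\leq4h-2H(X)$. We have
$$D+D'=(m+D)-(m-D')=(m+D')-(m-D),$$
so the analogue of \eqref{eq:sub} gives $H(D+D')\leq h+\Lambda$. Since
$X=(m-2D')+2(D+D')$, the forms $m-2D'$ and $D+D'$ determine $m,D,D'$. Thus
$3h-\Lambda\leq2h+\Lambda$, and so $H(X)\leq\frac74h$.
\end{proof}

\section{Arithmetic Construction: Proof of
\texorpdfstring{Theorem~\ref{thm:large}}{the bound for large k}}

We use the quadratic construction of \cite{GR,Sae}, with the number of primes
optimized.

\largethm*
\begin{proof}
Let $z=(\log k)(\log\log k)^2$, and let $Q$ be the product of the $m$ odd primes
up to $z$. Then $m\geq\log Q/\log z$, and $\log Q=\Theta(z)$ by Chebyshev's
estimates. Let $X$ be uniform on $\{0,\dots,Q-1\}$, and let $D$ be the least
nonnegative residue of $X^2$ modulo $Q$.

Fix $1\leq j<k$. For each prime $p\mid Q$ with $p\nmid j$, the quadratic
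$X-jX^2$ takes $(p+1)/2$ values modulo $p$. At most $\log_2k$ primes divide $j$,
and $\prod_{p\mid Q}(1+1/p)\leq z$. So $X-jD$ occupies at most $2^{-m}kzQ$
classes modulo $Q$. It takes at most $k$ values in each class. Therefore
$$\alpha_k\leq\frac{\log(2^{-m}k^2zQ)}{\log Q}
\leq1-\frac{\log2}{\log z}+O\Big(\frac1{(\log z)^2}\Big),$$
which is the stated bound.
\end{proof}

\section{The Arithmetic Kakeya Exponent: Proof of
\texorpdfstring{Theorem~\ref{thm:kakeya}}{the Kakeya bound}}
\label{sec:kakeya}

Write $\beta=1+\delta$. We may assume that $\delta>0$. The proof has four
steps.
\begin{enumerate}
\item We pass to a limiting pair $g$ that attains $\beta$ for all rational
slopes at once.
\item We recast two ingredients of Katz and Tao \cite[\S\S3--4]{KT02} in terms
of conditional entropy. These are their iteration step and their corners.
\item We prove a new inequality for $g$ conditioned on an arbitrary variable.
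It becomes stronger when a single slope retains unusually high entropy.
\item The Katz--Tao argument conditions $g$ twice, and each time one slope does
retain high entropy. We rerun their argument with the new inequality.
\end{enumerate}

\subsection{A limiting pair}
Let $R^{(n)}$ be increasing finite sets with union $\QQ$, so that
$\sigma(R^{(n)})\to\beta$. By Lemma~\ref{lem:typical}, there are injective pairs
$g^{(n)}=(Y^{(n)},T^{(n)})$ such that
$$H(T^{(n)})/h_n\to\beta,\qquad\text{where }
h_n=\max_{t\in R^{(n)}}H(L_t(g^{(n)}))>0.$$
Fix a nonprincipal ultrafilter $\omega$ on the positive integers. From now on, a
\emph{variable} is a sequence of random variables indexed by $n$, all
constructions are performed separately for each $n$, and
$$\HH(Z\mid W)=\lim_{n\to\omega}H(Z^{(n)}\mid W^{(n)})/h_n .$$
Every $Z$ below is a function of boundedly many copies of $g=(g^{(n)})$, so
these limits are finite. They obey all the usual entropy inequalities. By
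construction,
\begin{equation}\label{eq:extremal}
\HH(g)=\HH(T)=\beta,\qquad\HH(L_t)\leq1,\qquad
\HH(g\mid L_t)\geq\delta\qquad(t\in\QQ).
\end{equation}

We say that $s$ is a \emph{slope bound} for $(g,W)$ if $\HH(L_t\mid W)\leq s$
for all but finitely many $t\in\QQ$. In that case
\begin{equation}\label{eq:basic}
\HH(g\mid W)\leq\beta s.
\end{equation}
Indeed, choose $R$ with $\sigma(R)\leq\beta+\eps$, translate it to avoid the
exceptional slopes, apply Lemma~\ref{lem:cond}, and let $\eps\to0$.

\subsection{The Katz--Tao ingredients}

\begin{lemma}\label{lem:step}
Let $g,W,\phi$ be jointly distributed, with $\phi$ rational-valued, and let $s$
be a slope bound for $(g,W)$. Let $r\in\QQ$, and let $\psi$ be a rational linear
form in $Y,T$ that is not a multiple of $L_r$. Then
$$\HH(g,\phi\mid W)+\delta\,\HH(\phi+\psi\mid W)
\leq\beta\Big(s+\sup_{c\in\QQ^\times}\HH(\phi+cL_r\mid W)\Big).$$
\end{lemma}
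\begin{proof}
Put $Z=\phi+\psi$. For $t\neq r$, write $\psi=b_tL_t+c_tL_r$; here $c_t\neq0$
with at most one exception. The pairs $(L_t,Z)$ and $(L_t,\phi+c_tL_r)$
determine each other. Hence
$$s+\sup_{c\in\QQ^\times}\HH(\phi+cL_r\mid W)-\HH(Z\mid W)$$
is a slope bound for $g$ given $(W,Z)$. Also
$\HH(g\mid W,Z)=\HH(g,\phi\mid W)-\HH(Z\mid W)$. Now apply \eqref{eq:basic}.
\end{proof}

Given $W$, a \emph{copy of $g$ over $L_r$} is a pair $g'$ such that $(W,g')$ has
the law of $(W,g)$, we have $L_r(g')=L_r(g)$, and $g'$ is conditionally
independent of all earlier variables given $(W,L_r(g))$. We write
$g_i=(Y_i,T_i)$ for copies, and $\HH_W$ for entropy conditioned on $W$.

\begin{lemma}\label{lem:corner}
Let $w=\HH_W(g)$, and suppose that $\HH_W(L_t)\leq s$ for all $t$ outside a
finite set $F$. There is a number $u\geq0$ such that the following holds for
every $\eps>0$. There are slopes $r_1,r_2,r_3\notin F$ with $r_2,r_3\neq r_1$
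such that, if $g_2=g$, and $g_1$ and $g_3$ are copies of $g_2$ over $L_{r_1}$
and $L_{r_2}$ respectively, then:
\begin{enumerate}[label=(\alph*)]
\item $\HH_W(g_2,g_3)\geq2w-s$ and $\HH_W(g_1,g_3)\geq3w-2s$;
\item $\HH_W(L_{r_3}(g_1),g_3)\geq w+s-u-\eps$;
\item for each $c\in\QQ^\times$, the variable $\nu_c=T_3+cL_{r_1}(g_2)$
satisfies $\HH_W(L_t(g_2),\nu_c)\leq2s-u$ for all but finitely many $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $u$ by
$$2s-u=\sup\HH_W(L_t(g),L_{t'}(g')),$$
where $r,t,t'\notin F$, both $t$ and $t'$ differ from $r$, and $g'$ is a copy of
$g$ over $L_r$. Then $u\geq0$. Choose $r_1,r_2,r_3$ so that
$$\HH_W(L_{r_3}(g_1),L_{r_2}(g_2))\geq2s-u-\eps.$$

Adjoining a copy over $L_r$ with $r\notin F$ increases the entropy by
$w-\HH_W(L_r)\geq w-s$. This gives (b). It also gives (a), because $g_1$ and
$g_3$ determine $L_{r_1}(g_2)$ and $L_{r_2}(g_2)$, and hence $g_2$.

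For (c), let $t\neq r_1,r_2$ and put $\kappa=c(t-r_1)/(t-r_2)\neq0$. Since
$L_{r_2}(g_2)=L_{r_2}(g_3)$,
$$\nu_c-c\,\frac{r_1-r_2}{t-r_2}\,L_t(g_2)=T_3+\kappa L_{r_2}(g_3)
=\kappa L_{t'}(g_3),\qquad t'=r_2+\frac1\kappa .$$
Thus $\HH_W(L_t(g_2),\nu_c)=\HH_W(L_t(g_2),L_{t'}(g_3))$. The map $t\mapsto t'$
is injective and $t'\neq r_2$. So, with finitely many exceptions $t$, this
entropy is one of those in the supremum.
\end{proof}

\subsection{A conditional inequality}
Define
\begin{align*}
K_0&=\delta^3-\delta^5,&K_1&=8\delta^3+14\delta^2+9\delta+2,\\
K_2&=\delta^4+\delta^3,&K_3&=4\delta^4+16\delta^3+23\delta^2+14\delta+3.
\end{align*}

\begin{proposition}\label{prop:key}
Let $W$ be any variable jointly distributed with $g$, and let $s$ be a slope
bound for $(g,W)$. Then, for every $a\in\QQ$,
$$K_1\HH_W(g)+K_2\HH_W(L_a)\leq K_3s+K_0.$$
\end{proposition}

The slope $a$ may be one of the exceptions to the slope bound, and this is how
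we will use the proposition. The new idea in its proof is to attach an
\emph{unconditioned} copy of $g$ along $L_a$. This forces the sums of $L_a$ with
other variables to have large entropy, even after conditioning on $W$.

\begin{proof}
Put $w=\HH_W(g)$ and $v=\HH_W(L_a)$. Apply Lemma~\ref{lem:corner} with a set $F$
that contains $a$, and write $u'=u+\eps$. We adjoin two more pairs.
\begin{itemize}
\item Let $g_4$ be a copy of $g_1$ over $L_{r_3}$, given $W$.
\item Let $g_5$ have the law of $g$, satisfy $L_a(g_5)=L_a(g_4)$, and be
conditionally independent of $(W,g_1,\dots,g_4)$ given $L_a(g_4)$ alone.
\end{itemize}
With all suprema over $c\in\QQ^\times$, put
$$\rho=\sup\HH_W(\nu_c),\quad
\zeta_1=\sup\HH_W(T_3+cL_{r_3}(g_1)),\quad
\zeta_2=\sup\HH_W(T_3+cL_a(g_4)).$$
We prove four inequalities, using throughout that $T_i$ determines $g_i$.

First, $\HH_W(g_2\mid\nu_c)=\HH_W(g_2,g_3)-\HH_W(\nu_c)$. By
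Lemma~\ref{lem:corner}(c), the number $2s-u-\HH_W(\nu_c)$ is a slope bound for
$g_2$ given $(W,\nu_c)$. So \eqref{eq:basic} and Lemma~\ref{lem:corner}(a) give
\begin{equation}\label{eq:one}
\delta\rho\leq\beta(2s-u)-(2w-s).
\end{equation}

Second, apply Lemma~\ref{lem:step} to $g_1$ with $\phi=T_3$, $r=r_1$, and
$\psi=cL_{r_3}(g_1)$. Since $L_{r_1}(g_1)=L_{r_1}(g_2)$, taking the supremum over
$c$ gives
\begin{equation}\label{eq:two}
3w-2s+\delta\zeta_1\leq\beta(s+\rho).
\end{equation}

Third, Lemma~\ref{lem:corner}(b) shows that
\begin{equation}\label{eq:indep}
\HH_W(g_4,g_3)=\HH_W(L_{r_3}(g_1),g_3)+\HH_W(g\mid L_{r_3})\geq2w-u'.
\end{equation}
Apply Lemma~\ref{lem:step} to $g_4$ with $\phi=T_3$, $r=r_3$, and
$\psi=cL_a(g_4)$. This gives
\begin{equation}\label{eq:three}
2w-u'+\delta\zeta_2\leq\beta(s+\zeta_1).
\end{equation}

Fourth, \eqref{eq:indep} says that $g_4$ and $g_3$ have mutual information at
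most $u'$ given $W$. The same is then true of $L_a(g_4)$ and $g_3$. Together
with \eqref{eq:extremal}, this yields
\begin{align*}
\HH_W(g_5,T_3)&=\HH_W(L_a(g_4),g_3)+\HH(g\mid L_a)\geq v+w-u'+\delta,\\
\HH_W(T_3+T_5)&\geq\HH_W(T_5\mid T_3)\geq v-u'+\delta.
\end{align*}
By \eqref{eq:extremal}, the number $1$ is a slope bound for $(g_5,W)$. Apply
Lemma~\ref{lem:step} to $g_5$ with $\phi=T_3$, $r=a$, and $\psi=T_5$, to get
\begin{equation}\label{eq:four}
v+w-u'+\delta+\delta(v-u'+\delta)\leq\beta(1+\zeta_2).
\end{equation}

Now \eqref{eq:four} and \eqref{eq:three} give in turn
$$\zeta_2\geq v+\frac{w+\delta^2-1}{\beta}-u',\qquad
\zeta_1\geq\frac{2w+\delta v}{\beta}
+\frac{\delta(w+\delta^2-1)}{\beta^2}-s-u'.$$
Substituting the last bound and \eqref{eq:one} into \eqref{eq:two}, we obtain
\begin{multline*}
\Big(3+\frac{2\delta}\beta+\frac{\delta^2}{\beta^2}+\frac{2\beta}\delta\Big)w
+\frac{\delta^2}\beta v\\
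\leq\Big(2+\delta+\beta+\frac{\beta(2\beta+1)}\delta\Big)s
+\frac{\delta^2(1-\delta^2)}{\beta^2}
+\Big(\delta-\frac{\beta^2}\delta\Big)u+\delta\eps .
\end{multline*}
The coefficient of $u$ is negative, so we may discard that term. Let
$\eps\to0$ and multiply by $\delta\beta^2$.
\end{proof}

\subsection{Completing the proof}

\kakeyathm*
\begin{proof}
Apply Lemma~\ref{lem:corner} with $W$ constant, $w=\beta$, $s=1$, and
$F=\varnothing$. Write $u'=u+\eps$ and $\rho=\sup_{c\in\QQ^\times}\HH(\nu_c)$,
and put
$$\Delta=K_3-K_1-K_2=3\delta^4+7\delta^3+9\delta^2+5\delta+1>0.$$
We use Proposition~\ref{prop:key} once to bound $\rho$ from above, and once to
bound it from below.

For the upper bound, condition $g_2$ on $\nu_c$. The variables $\nu_c$ and
$L_{r_1}(g_2)$ determine $T_3$, hence $g_3$, hence $L_{r_2}(g_2)$, and hence
$g_2$. So
$$\HH(L_{r_1}(g_2)\mid\nu_c)=\HH(g_2\mid\nu_c)\geq2\delta+1-\HH(\nu_c).$$
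By Lemma~\ref{lem:corner}(c), the number $2-u-\HH(\nu_c)$ is a slope bound.
Proposition~\ref{prop:key} with $a=r_1$ gives
$$(K_1+K_2)\big(2\delta+1-\HH(\nu_c)\big)\leq K_3\big(2-u-\HH(\nu_c)\big)+K_0.$$
Since $K_3\geq\Delta$, it follows that
\begin{equation}\label{eq:upper}
\rho\leq2-\frac{(K_1+K_2)(2\delta-1)-K_0}{\Delta}-u.
\end{equation}

For the lower bound, condition $g_1$ on $\mu=T_3+L_{r_3}(g_1)$, and put
$m=\HH(\mu)$. Parts (a) and (b) of Lemma~\ref{lem:corner} give
\begin{gather*}
\HH(g_1\mid\mu)\geq3\delta+1-m,\qquad
\HH(L_{r_3}(g_1)\mid\mu)\geq\beta+1-u'-m,\\
m\geq\HH(T_3\mid L_{r_3}(g_1))\geq\beta-u'.
\end{gather*}
For $t\neq r_1,r_3$, the variable $\mu$ is a multiple of $L_t(g_1)$ plus some
$\nu_c$ with $c\neq0$. So $1+\rho-m$ is a slope bound.
Proposition~\ref{prop:key} with $a=r_3$ gives
$$K_1(3\delta+1)+K_2(\beta+1-u')+\Delta m\leq K_3(1+\rho)+K_0.$$
Inserting $m\geq\beta-u'$ and using $K_2+\Delta\leq K_3$, we find that
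\begin{equation}\label{eq:lower}
\rho\geq\delta+\frac{2\delta K_1+K_2-K_0}{K_3}-u'.
\end{equation}

When we compare \eqref{eq:upper} with \eqref{eq:lower}, the terms in $u$
cancel. Letting $\eps\to0$ leaves
$$\delta+\frac{\delta^5+17\delta^4+28\delta^3+18\delta^2+4\delta}{K_3}
+\frac{3\delta^5+17\delta^4+18\delta^3+4\delta^2-5\delta-2}{\Delta}\leq2.$$
After clearing denominators, this becomes $P(\delta)\leq0$, where
$$P(z)=27z^9+226z^8+690z^7+1078z^6+845z^5+136z^4-319z^3-277z^2-94z-12.$$
The function $P(z)/z^4$ is increasing on $(0,\infty)$, and
$P(0.673)=0.187\ldots>0$. Hence $\delta<0.673$.
\end{proof}

\end{document}
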